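# Embedding stratified spaces in codimension at least three

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine when a finite simplicial complex of dimension $k\le d-3$ embeds in $\mathbb R^d$. It does so exactly when its configurations of at most $r$ points can be sent coherently to configurations in $\mathbb R^d$, where $r$ is any integer with $r(d-k-2)\ge d-2$. The classical two-point criterion of Haefliger and Weber is complete only for $2d\ge 3k+3$, whereas ours is complete in every codimension at least three.

We also give a criterion involving only the exit-path $(\infty,1)$-category. It follows that, in these codimensions, embeddability of a compact triangulated stratified space is an invariant of its stratified homotopy type.

**Keywords:** stratified spaces, embeddings of polyhedra, configuration categories, exit paths, surgery.

## 1. Introduction

A topological defect in a $d$-dimensional field theory is supported on a stratified subspace of spacetime. Before asking which labels a defect can carry, one may ask which stratified spaces can support one, that is, which of them embed in $\mathbb R^d$. The question also arises when stratified bordism categories are built from embedded models. For that purpose Andrade [And26, Chapter 4] embeds finite conically smooth stratified spaces in large Euclidean spaces, and conjectures that $\mathbb R^{2k+1}$ suffices in dimension $k$.

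Below $2k+1$ there are obstructions even to a topological embedding. Describing them is the embedding problem for polyhedra, which goes back to van Kampen. An embedding of a $k$-dimensional complex $K$ gives an equivariant map $\mathrm{Conf}_2(K)\to\mathrm{Conf}_2(\mathbb R^d)$ of configuration spaces. Weber [Web67], following Haefliger [Hae63], proved that such a map implies embeddability when $2d\ge 3k+3$. For every pair $(k,d)$ with $d-k\ge3$ outside this metastable range, the implication is false [SSS98].

In this paper we give a complete homotopy-theoretic criterion for all $d-k\geq 3$. It is phrased in terms of basics and exit paths, the objects through which one defines factorization algebras and tangential structures on a stratified space.

### Main results

A *formal embedding of order $r$* assigns to each family of at most $r$ disjoint basic open subsets of $K$ a family of as many disjoint disks in $\mathbb R^d$. The assignment must respect inclusions up to coherent homotopy (Definition 2.2). It gives equivariant maps $\mathrm{Conf}_n(K)\to\mathrm{Conf}_n(\mathbb R^d)$ for $n\le r$, compatible with forgetting points and with collisions of points. It is also the kind of datum that turns an $\mathbb E_d$-algebra into coefficients for factorization homology over $K$.

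**Theorem A (The configuration criterion).** *Let $K$ be a finite simplicial complex of dimension $k\le d-3$, and let $r$ be an integer with*
$$r(d-k-2)\ \ge\ d-2 .$$
*Then $K$ embeds piecewise linearly in $\mathbb R^d$ if and only if it admits a formal embedding of order $r$ into $\mathbb R^d$.*

The first case beyond Weber's theorem is that of $4$-complexes in $\mathbb R^7$. There, five points suffice.

For the second result, let $X$ be a compact stratified space locally of the form $\mathbb R^i\times\mathsf C(Z)$, for instance a conically smooth one. We call $X$ *triangulated* if it carries a finite triangulation in which every stratum is a union of open simplices. Compact Whitney stratified sets admit such triangulations [Gor78]. Every small $(\infty,1)$-category has a dualizing diagram of chain complexes. A *$d$-complement* is, roughly, a diagram of simply connected spaces realizing its $(d-1)$-fold shift (Definition 2.4).

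**Theorem B (The exit-path criterion).** *A compact triangulated stratified space $X$ of dimension at most $d-3$ embeds topologically in $\mathbb R^d$ if and only if $\mathsf{Exit}(X)$ admits a $d$-complement.*

**Corollary C (Stratified homotopy invariance).** *Let $X$ and $X'$ be compact triangulated stratified spaces of dimension at most $d-3$, with equivalent exit-path $(\infty,1)$-categories. Then $X$ embeds in $\mathbb R^d$ if and only if $X'$ does. This applies in particular when $X$ and $X'$ are stratified homotopy equivalent.*

*Why must collisions be recorded?* The counterexamples of [SSS98] include complexes that map to $\mathbb R^d$ with arbitrarily small point inverses. Such a complex has an equivariant map $\mathrm{Conf}_n(K)\to\mathrm{Conf}_n(\mathbb R^d)$ for every $n$, and yet it does not embed.

*Why is no disjunction theorem needed?* We do not deform a formal embedding into an embedding. We use it only to build spaces that play the role of the local and global complements of $K$. Surgery then builds a sphere around $K$ out of these spaces.

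*Why codimension three?* The inequality $k<d-2$ makes the complements simply connected. It also makes the homotopy limits defining them commute with homology.

### Related work

For manifolds, the passage beyond the metastable range is the subject of embedding calculus [GW99, GK15]. Boavida de Brito and Weiss recast that calculus through configuration categories [BW18], and treated locally flat embeddings of manifolds in codimension at least three [BW24]. Definition 2.2 adapts their notion, using the poset of basics of a stratified space as in [AFT17]. For complexes, Arone and Krushkal [AK23] constructed a tower of obstructions from configuration spaces and forgetful maps. To my knowledge, no complete criterion of this kind was known for polyhedra outside the metastable range.

Three ideas are borrowed.

- Tillmann and Weiss [TW17], and Tillmann [Til19] for complexes, recover the complement of a *given* embedding as a homotopy limit of complements of finite sets. We use such a limit to define complements when no embedding is given.
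- Our estimates use polynomial functors in the manner of Dold–Puppe [DP61] and Pirashvili [Pir00]. They are close in spirit to [Wei04].
- For a closed manifold, Theorem B is a form of the Browder–Casson–Haefliger–Sullivan–Wall embedding theorem [Wal99, §11]. Surgery one stratum at a time goes back to Browder and Quinn [BQ75], and the dualizing diagram is a categorical version of Klein's dualizing spectrum [Kle01].

### Outline

Section 2 sets up formal embeddings and complements. Section 3 constructs a complement from a formal embedding, and Section 4 constructs an embedding from a complement. Section 5 passes to exit paths, and Section 6 lists what remains open. The Appendix states the main results that we quote.

## 2. Formal embeddings and complements

Throughout, $K$ is a non-empty finite simplicial complex of dimension $k\le d-3$. Limits and colimits are homotopical unless called strict. We write $\mathcal P$ for the poset of non-empty simplices of $K$, and $\mathcal P^\triangleleft$ for the same poset with $\emptyset$ adjoined. For a simplex $\sigma$, let $U_\sigma$ be its open star, with $U_\emptyset=K$. Put
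$$A_\sigma=K\setminus U_\sigma,\qquad q(\sigma)=d-\dim\sigma,\qquad q(\emptyset)=d+1 .$$

### 2.1 Formal embeddings

**Definition 2.1.** A *basic* in $K$ is the image of an open embedding $U_\sigma\to K$, with $\sigma\neq\emptyset$, that carries each open simplex into itself. Let $\mathsf D_r(K)$ be the poset of disjoint unions of at most $r$ basics, ordered by inclusion, with a greatest element $\top$ adjoined. We declare $\pi_0(\top)$ to be a point.

Let $\mathsf{Disk}_d$ be the $(\infty,1)$-category of finite disjoint unions of copies of $\mathbb R^d$ and framed embeddings between them. The space of morphisms from $n$ disks to one disk is equivalent to $\mathrm{Conf}_n(\mathbb R^d)$.

**Definition 2.2.** A *formal embedding of order $r$* of $K$ into $\mathbb R^d$ is a functor $f\colon\mathsf D_r(K)\to\mathsf{Disk}_d$ together with a natural bijection $\pi_0f(V)\cong\pi_0V$.

**Proposition 2.3.** *A piecewise linear embedding $K\subset\mathbb R^d$ determines a formal embedding of every order.*

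*Proof.* Triangulate $\mathbb R^d$ so that a subdivision of $K$ is a full subcomplex. Let $N$ be the union of the open stars of its vertices. Discarding the other barycentric coordinates and renormalizing defines a retraction $\rho\colon N\to K$. The straight-line homotopy preserves the fibres of $\rho$, so $\rho^{-1}(b)$ is contractible for every basic $b$.

Let $O\subset\mathbb R^d$ be open and contractible, and let $D\subset O$ be a ball. For finite $S\subset D$, the map $D\setminus S\to O\setminus S$ is a homology equivalence of simply connected spaces. The Fadell–Neuwirth fibrations then give $\mathrm{Conf}_n(D)\simeq\mathrm{Conf}_n(O)$.

Hence the presheaf $\mathrm{Emb}^{\rm fr}(-,\rho^{-1}V)$ on $\mathsf{Disk}_d$ is representable, by one disk for each component of $V$. Sending $V$ to this presheaf and $\top$ to $\mathrm{Emb}^{\rm fr}(-,\mathbb R^d)$ defines $f$, by the Yoneda lemma. ∎

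### 2.2 Complements

For a small $(\infty,1)$-category $\mathcal C$, let $\mathcal C^\triangleleft$ be obtained by adjoining an initial object $\emptyset$. Define
$$\omega_{\mathcal C}\colon(\mathcal C^\triangleleft)^{\rm op}\to D(\mathbb Z),\qquad \omega_{\mathcal C}(x)=\lim_{y\in\mathcal C}\,C_*\mathrm{Map}_{\mathcal C^\triangleleft}(x,y).$$
The complex $\omega_{\mathcal C}(\emptyset)$ computes the cohomology of $\mathcal C$, so it has a unit class $1$.

**Definition 2.4.** A *$d$-complement* of $\mathcal C$ is a functor $E$ from $(\mathcal C^\triangleleft)^{\rm op}$ to simply connected spaces, with an equivalence $\widetilde C_*E\simeq\omega_{\mathcal C}[d-1]$, such that $1\in H_{d-1}(E_\emptyset)$ is represented by a map $S^{d-1}\to E_\emptyset$.

**Observation 2.5.** The standard cochain complex for a limit over $\mathcal P$ gives
$$\omega_{\mathcal P}(\sigma)\simeq C^*(K,A_\sigma)\simeq C_c^*(U_\sigma).$$
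Write $\Omega_\sigma=\omega_{\mathcal P}(\sigma)[d-1]$. This complex has one generator in degree $q(\tau)-1$ for each non-empty simplex $\tau\supseteq\sigma$. Its differential is the simplicial coboundary, and the structure maps are inclusions.

By Alexander duality, these are the reduced chains one expects for the complement of $K$ near $\sigma$. For $\sigma=\emptyset$ they are those of $\mathbb R^d\setminus K$, and the unit class is the sphere at infinity.

The following statement contains Theorem A.

**Theorem 2.6.** *If $r(d-k-2)\ge d-2$, the following are equivalent.*

1. *$K$ embeds piecewise linearly in $\mathbb R^d$.*
2. *$K$ admits a formal embedding of order $r$.*
3. *$\mathcal P$ admits a $d$-complement.*
4. *$K$ embeds topologically in $\mathbb R^d$.*

The implication (1)⇒(2) is Proposition 2.3, and (4)⇒(1) is Bryant's theorem (A.5). The other two are Theorems 3.1 and 4.1 below. The value $r=1$ can occur only for $k=0$. In that case (1) holds, and we may use a larger $r$ to obtain (3).

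We will need to tidy up approximate complements.

**Lemma 2.7 (Cellular replacement).** *Let $E'$ be a functor from $(\mathcal P^\triangleleft)^{\rm op}$ to simply connected spaces with finitely generated homology groups. Suppose given a map $\widetilde C_*E'\to\Omega$ inducing isomorphisms on $H_i$ for $i\le d-1$, and a map $S^{d-1}\to E'_\emptyset$ representing $1$. Then $\mathcal P$ has a $d$-complement $E$ in which each $E_\sigma$ is a finite CW complex containing the strict colimit $\partial E_\sigma=\operatorname{colim}_{\tau\supsetneq\sigma}E_\tau$ as a subcomplex.*

*Proof.* Take $E'$ to be a strict diagram. We construct $E_\sigma\to E'_\sigma$, with $\dim E_\sigma\le q(\sigma)-1$, by descending induction on $\dim\sigma$.

Put $n=\min(q(\sigma),d)-1$. The free complex $\Omega_\sigma$ vanishes above degree $n$, so $H_n(E'_\sigma)$ is free. Let $Z$ be the $n$-skeleton of a minimal CW model of $E'_\sigma$ [Hat02, Proposition 4C.1]. It is finite and simply connected, and $\widetilde C_*Z\to\Omega_\sigma$ is an equivalence.

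Since $\dim\partial E_\sigma\le q(\sigma)-2\le n$, the map $\partial E_\sigma\to E'_\sigma$ is homotopic to a cellular map into $Z$. Let $E_\sigma$ be its mapping cylinder, mapped to $E'_\sigma$ by the homotopy. For $\sigma=\emptyset$ we have $n=d-1$, so the given sphere also compresses into $Z$. ∎

## 3. From configurations to complements

**Theorem 3.1.** *Suppose that $r\ge2$ and $r(d-k-2)\ge d-2$. If $K$ admits a formal embedding $f$ of order $r$, then $\mathcal P$ admits a $d$-complement.*

The proof has three steps.

- **Step 1.** From $f$ we build spaces $F_\sigma(V)$, modelling the complement of a union of basics $V$ in a ball around $U_\sigma$.
- **Step 2.** We bound the derived limits, over $V$, of polynomial functors of $\pi_0V$.
- **Step 3.** We let $V$ fill out $K$ by taking a limit, and compute the homology of that limit.

### 3.1 Complements of finitely many basics

**Construction 3.2.** Let $e\colon D\to D'$ be a morphism of $\mathsf{Disk}_d$, and let $b\in\pi_0D'$. Consider the fibre at $e$ of the restriction map
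$$\mathrm{Map}(D\sqcup\mathbb R^d,D')\to\mathrm{Map}(D,D').$$
Let $\Phi_b(e)$ be the component of this fibre in which the extra disk lands in $b$. It is equivalent to the disk $b$ with the centres of the disks of $D$ removed, so it is a wedge of $(d-1)$-spheres.

Restriction is a natural transformation of bifunctors. Hence $\Phi$ is functorial on the twisted arrow category, contravariantly in $D$ and covariantly in $(D',b)$. Linking numbers identify $H_{d-1}\Phi_b(e)$ naturally with the group of functions $\pi_0D\to\mathbb Z$ supported on the components that map to $b$.

For $x$ in the interior of a simplex $\tau$, and $0<t<1$, put
$$V(x,t)=\{(1-t)x+ty: y\in U_\tau\}.$$
We call this a *round basic* with centre $x$. Let $\mathcal V$ be the inclusion poset of finite unions of round basics with pairwise disjoint closures. Let $\mathcal V_n$ be the subposet of those with at most $n$ components.

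Fix $\sigma$. If $x\in U_\sigma$, then $V(x,t)\subset U_\sigma$, and we call this basic *inner*. Otherwise $V(x,t)\cap A_\sigma$ is star-shaped about $x$, hence contractible, and we call the basic *outer*.

**Construction 3.3.** For $\sigma\in\mathcal P^\triangleleft$ and $V\in\mathcal V_{r-1}$, let $\mathcal Q(\sigma,V)$ be the poset of pairs $(B,b)$, where $V\le B$ in $\mathsf D_r(K)$ and $b\subset U_\sigma$ is a component of $B$. The order is inclusion in both entries. The pair $(\top,*)$ is allowed only for $\sigma=\emptyset$. Put
$$F_\sigma(V)=\operatorname*{colim}_{(B,b)\in\mathcal Q(\sigma,V)}\Phi_b\big(f(V)\to f(B)\big).$$
The poset $\mathcal Q(\sigma,V)$ grows when $\sigma$ or $V$ shrinks. Left Kan extension along the resulting cocartesian fibration makes $F$ a functor on $(\mathcal P^\triangleleft\times\mathcal V_{r-1})^{\rm op}$.

**Lemma 3.4.** *The space $F_\sigma(V)$ is a wedge of $(d-1)$-spheres, and naturally in $(\sigma,V)$,*
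$$H_{d-1}F_\sigma(V)\cong H^0(V,V\cap A_\sigma).$$

*Proof.* If $\sigma=\emptyset$, then $(\top,*)$ is a greatest element, and the claim follows from Construction 3.2.

Let $\sigma\neq\emptyset$. Let $\mathcal Q'$ be the poset of basics $b\subset U_\sigma$ that contain or miss each component of $V$. The projection $p\colon\mathcal Q(\sigma,V)\to\mathcal Q'$ has the left adjoint $s(b)=(b\cup V,b)$. This is where the $r$-th component is used. The functor $\Phi$ sends the counit $sp\le\mathrm{id}$ to homology equivalences of simply connected spaces, hence to equivalences. Since a right adjoint is cofinal,
$$F_\sigma(V)\simeq\operatorname*{colim}_{b\in\mathcal Q'}\Phi_b\big(f(V)\to f(b\cup V)\big).$$

Let $b_0$ be $U_\sigma$ minus the closures of the outer components of $V$. We claim that $b_0$ is a basic. Enlarge the outer components $V(x,t)$ slightly to $V(x,t')$, keeping their closures disjoint. Their centres lie outside $U_\sigma$, and each open ray from a centre lies in a single open simplex. Reparametrizing these rays by a homeomorphism $(0,t']\cong(t,t']$ gives a homeomorphism $U_\sigma\cong b_0$ preserving open simplices.

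Every $b\in\mathcal Q'$ misses the outer components, and therefore their closures. So $b_0$ is the greatest element of $\mathcal Q'$, and it contains exactly the inner components. Linking numbers give a natural injection $H_{d-1}F_\sigma(V)\to H^0(V)$, whose image consists of the functions vanishing on the outer components. ∎

### 3.2 Limits of polynomial functors

In this subsection $\sigma$ is fixed, and we write $A=A_\sigma$. For $V\in\mathcal V$, let $\pi V$ be the pointed set consisting of the inner components and a base point. Sending outer components to the base point makes $\pi$ a functor $\mathcal V\to\mathsf{Fin}_*$. Note that $H^0(V,V\cap A)=\mathrm{Map}_*(\pi V,\mathbb Z)$.

Let $\Psi\colon\mathsf{Fin}_*^{\rm op}\to\mathsf{Ab}$ be a functor. The self-maps of $T$ that send one element to the base point and fix the others induce commuting idempotents $e_i$ on $\Psi(T)$. They split it as
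$$\Psi(T)=\bigoplus_{S\subset T\setminus *}\Psi_S ,$$
where $e_i$ acts on $\Psi_S$ as $0$ for $i\in S$, and as $1$ otherwise. We say that $\Psi$ has *degree at most $n$* if $\Psi_S=0$ whenever $|S|>n$. This condition passes to subfunctors, quotients and extensions. Degrees add under tensor products.

Let $W$ be either $K$ or an element of $\mathcal V$. Write $\mathcal V(W)$ and $\mathcal V_n(W)$ for the subposets of elements contained in $W$. If $W=K$, let $P_\bullet$ be the pointed simplicial set $K/A$, formed after ordering the vertices. If $W\in\mathcal V$, let $P_\bullet$ be the constant simplicial set $\pi W$.

**Lemma 3.5.**

1. *For every functor $\Psi$ from $\mathsf{Fin}_*^{\rm op}$ to a complete $(\infty,1)$-category,*
$$\lim_{V\in\mathcal V(W)}\Psi(\pi V)\simeq\operatorname{Tot}\Psi(P_\bullet).$$
*This equivalence is compatible with the comparison maps obtained by applying a functor to a limit.*
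2. *Let $\Psi$ take values in abelian groups and have degree at most $n\le n'$. Then the derived limits $\lim^s\Psi\pi$ over $\mathcal V(W)$ and over $\mathcal V_{n'}(W)$ agree. The normalized cochains $N^s\Psi(P_\bullet)$, and hence these derived limits, vanish for $s>n\dim P_\bullet$.*

*Proof.* Let $\widehat V$ be the mapping cone of $V\cap A\to V$. It is naturally weakly equivalent to $\pi V$, and $\widehat W\simeq|P_\bullet|$.

Given at most $n$ points of $W$, the elements of $\mathcal V_{n'}(W)$ containing them form a non-empty cofiltered poset: use small round basics centred at the points. By (A.1), the colimit of the products $V^a\times(V\cap A)^b$ is therefore $W^a\times(W\cap A)^b$ whenever $a+b\le n$. The space $\widehat V^n$ is a finite colimit of such products, so
$$\operatorname*{colim}_{V\in\mathcal V_{n'}(W)}\widehat V^{\,n}\simeq\widehat W^{\,n}. \tag{3.1}$$
The same holds over $\mathcal V(W)$, for every $n$.

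(1) Let $\mathcal F$ be the $(\infty,1)$-category of finite pointed sets with a pointed map to $\widehat W$. Consider the functor $\mathcal V(W)\to\mathcal F$. Its comma category under an object $T\to\widehat W$ has as classifying space a fibre of
$$\operatorname{colim}_V\mathrm{Map}_*(T,\widehat V)\to\mathrm{Map}_*(T,\widehat W).$$
This fibre is contractible by (3.1), so the functor is cofinal. The functor $P_\bullet\colon\Delta^{\rm op}\to\mathcal F$ is also cofinal, because realization commutes with finite products. Thus both sides of (1) are identified, by restriction, with the limit over $\mathcal F^{\rm op}$.

(2) For $\Psi(T)=\mathrm{Map}(T^n,G)$, both derived limits are $H^s(\widehat W^n;G)$ by (3.1). This functor has degree at most $n$. Any $\Psi$ of degree at most $n$ embeds in one of this form: take $G=\Psi(\langle n\rangle)$ and restrict along all maps $\langle n\rangle\to T$, where $\langle n\rangle$ has $n$ elements besides the base point.

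The cokernel again has degree at most $n$. So $\Psi$ has a resolution by such functors, which proves the first claim. The embedding also gives $N^s\Psi(P_\bullet)\subset N^sC^*(P_\bullet^n;G)$, and the latter vanishes for $s>n\dim P_\bullet$. ∎

Maps between finite wedges of $(d-1)$-spheres are determined up to homotopy by their effect on $H_{d-1}$. Consequently $\pi_jF_\sigma(V)=\Pi_j(\pi V)$, where
$$\Pi_j(T)=\pi_j\Big(\bigvee_{T\setminus*}S^{d-1}\Big)$$
is functorial through $H_{d-1}=\mathrm{Map}_*(T,\mathbb Z)$. By Hilton's theorem (A.2), its summand indexed by $S$ is a sum of groups $\pi_j(S^m)$ with $m\ge|S|(d-2)+1$. Hence
$$\deg\Pi_j\le\frac{j-1}{d-2}. \tag{3.2}$$

**Definition 3.6.** A diagram $C$ of connective complexes on $\mathcal V^{\rm op}$ is *tame* if $H_iC\cong\Psi_i\pi$ for functors $\Psi_i$ with finitely generated values, where $\Psi_0$ is constant and $\deg\Psi_i\le(i-1)/(d-2)$ for $i\ge1$.

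By Lemma 3.5, $H_iC$ contributes to the homology of $\lim C$ only in degrees at least $i-k\deg\Psi_i$. Since $k\le d-3$, this is at least $i/(d-2)$. In particular,
$$\lim\tau_{\ge i}C\ \text{ has no homology below degree } i/(d-2). \tag{3.3}$$

**Lemma 3.7.** *If $C$ and $C'$ are tame diagrams of complexes over $\mathbb F_p$, then $C\otimes C'$ is tame, and $\lim C\otimes\lim C'\to\lim(C\otimes C')$ is an equivalence.*

*Proof.* Tameness follows from the Künneth theorem. Apply (3.3) to $C$, to $C'$ and to the tensor products of their truncations. It shows that, in a given degree, both sides depend on only finitely many homology groups of $C$ and $C'$. We may therefore assume that each diagram has a single homology group. By Lemma 3.5(1), the claim is then the Eilenberg–Zilber theorem for cosimplicial vector spaces. ∎

### 3.3 The homology of the limit

Put $\ell=r(d-2)$. For $W\in\mathcal V$ define
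$$G_\sigma(W)=\lim_{V\in\mathcal V_{r-1}(W)}\tau_{\le\ell}F_\sigma(V),\qquad E'_\sigma=\lim_{W\in\mathcal V}G_\sigma(W).$$
Both are functorial in $\sigma$, which we drop from the notation when it is fixed.

**Lemma 3.8.** *The space $G(W)$ is the $\ell$-truncation of a wedge of $(d-1)$-spheres, and naturally $H_{d-1}G(W)\cong H^0(W,W\cap A)$.*

*Proof.* By (3.2), $\Pi_j$ has degree at most $r-1$ for $j\le\ell$. By Lemma 3.5, the limit of $\Pi_j\pi$ over $\mathcal V_{r-1}(W)$ is $\Pi_j(\pi W)$, and the higher derived limits vanish. Going up the finite Postnikov tower, we see that $G(W)$ is non-empty and connected. Its homotopy groups are $\Pi_j(\pi W)$ for $j\le\ell$ and zero above.

Choose a map to $G(W)$ from the wedge of spheres indexed by $\pi W\setminus *$, inducing the identity on $\pi_{d-1}$. Its projection to each $\tau_{\le\ell}F(V)$ is determined up to homotopy by homology. So for $j\le\ell$ it induces on $\pi_j$ the canonical isomorphism $\Pi_j(\pi W)\to\lim_V\Pi_j(\pi V)$. ∎

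Write $G_j=\tau_{\le j}G$. Maps between truncated wedges of $(d-1)$-spheres are again determined by $H_{d-1}$. So the homology groups of $G_j$ are functors of $\pi W$.

The values of $G$ are simply connected, so its Postnikov tower is principal as a tower of diagrams [HTT, §7.2.2]. Thus $G_1=*$, $G_\ell=G$, and for $2\le j\le\ell$ there are fibre sequences
$$G_j\to G_{j-1}\to\mathbf K_j,\qquad \mathbf K_j=K(\Pi_j\pi,\,j+1). \tag{3.4}$$

**Lemma 3.9.** *The chains on $\mathbf K_j$ and on $G_j$ are tame, with coefficients in $\mathbb F_p$ or in $\mathbb Z$.*

*Proof.* For $h\in\{j,j+1\}$, the space $K(\Pi_j(T),h)$ is a product indexed by the subsets $S\subset T\setminus *$ with $|S|\le(j-1)/(d-2)$. By the Künneth theorem, its mod $p$ homology in degree $i>0$ is spanned by products with at most $\lfloor i/j\rfloor$ factors of positive degree. As a functor of $T$ it therefore has degree at most
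$$\lfloor i/j\rfloor\,\frac{j-1}{d-2}\le\frac{i-1}{d-2}.$$
This treats $\mathbf K_j$. The Serre spectral sequence of $K(\Pi_j\pi,j)\to G_j\to G_{j-1}$ then treats $G_j$ by induction.

The integral homology groups are finitely generated, and $H_i(-;\mathbb Z)\otimes\mathbb F_p$ embeds naturally in $H_i(-;\mathbb F_p)$. So the bounds for all $p$ imply the integral bound. ∎

**Proposition 3.10.** *The space $E'_\sigma$ is simply connected with finitely generated homology groups, and the map*
$$C_*(E'_\sigma;\mathbb Z)\to\lim_{W\in\mathcal V}C_*(G_\sigma(W);\mathbb Z)$$
*is an equivalence.*

*Proof.* We have $\pi_t\lim\mathbf K_j=\lim^{j+1-t}\Pi_j\pi$. By Lemma 3.5 and (3.2), this group is finitely generated, and it vanishes unless
$$j+1-t\le k\,\frac{j-1}{d-2}<j-1 .$$
Hence $\lim\mathbf K_j$ is $2$-connected. By (3.4) and induction, each $\lim G_j$ is simply connected with finitely generated homotopy groups. This proves the first assertion.

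Fix a prime $p$. Call a diagram $Z$ of spaces on $\mathcal V^{\rm op}$ *convergent* if $C_*(\lim Z;\mathbb F_p)\to\lim C_*(Z;\mathbb F_p)$ is an equivalence. By Lemma 3.7, a finite product of convergent diagrams with tame chains is convergent.

The diagram $\mathbf K_j$ is a functor of $\pi W$. By Lemma 3.5(1), its convergence is equivalent to the same statement for the cosimplicial space $K(\Pi_j(P_\bullet),j+1)$. The terms of this cosimplicial space are simply connected. By Lemmas 3.9 and 3.5(2), its normalized reduced homology $N^s\widetilde H_t$ vanishes for $s>k(t-1)/(d-2)$. Since $k<d-2$, Bousfield's theorem (A.3) applies, and $\mathbf K_j$ is convergent.

Suppose that $G_{j-1}$ is convergent. Apply the Eilenberg–Moore theorem (A.3) first to the limit of (3.4), and then to its values. With $\mathbb F_p$ coefficients this gives
$$C_*(\lim G_j)\simeq\operatorname{Tot}C_*\big(\lim(G_{j-1}\times\mathbf K_j^\bullet)\big)\simeq\lim\operatorname{Tot}C_*(G_{j-1}\times\mathbf K_j^\bullet)\simeq\lim C_*(G_j).$$
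So $G=G_\ell$ is convergent, for every $p$. Both sides of the integral comparison map have finitely generated homology groups, so that map is an equivalence. ∎

*Proof of Theorem 3.1.* Truncation to the lowest homology group gives a natural map
$$\widetilde C_*G_\sigma(W)\to H^0(W,W\cap A_\sigma)[d-1]\simeq C^*(W,W\cap A_\sigma)[d-1].$$
Take the limit over $W$. By Proposition 3.10 and (A.1), we obtain a map $\widetilde C_*E'_\sigma\to\Omega_\sigma$, natural in $\sigma$.

By Lemma 3.8, the fibre of the displayed map has homology only in degrees $i\ge\ell+2$. There it is the homology of $G$, so by Lemma 3.9 it has some degree $n\le(i-1)/(d-2)$. It contributes to the limit only in degrees at least $i-nk$. Put $m=r(d-k-2)$.

- If $n\le r$, then $i-nk\ge\ell+2-rk=m+2$.
- If $n>r$, then $i-nk\ge n(d-k-2)+1\ge m+2$.

Thus $\widetilde C_*E'_\sigma\to\Omega_\sigma$ is an isomorphism on homology through degree $m+1\ge d-1$.

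Finally, $\Phi(\mathrm{id}_{f(\top)})\simeq S^{d-1}$ maps to $\Phi(f(V)\to f(\top))\simeq F_\emptyset(V)$, naturally in $V$. On homology it gives the constant function $1$. We get a map $S^{d-1}\to E'_\emptyset$ representing the unit class, and Lemma 2.7 completes the proof. ∎

## 4. From complements to embeddings

**Theorem 4.1.** *If $\mathcal P$ admits a $d$-complement, then $K$ embeds topologically in $\mathbb R^d$.*

If $d\le5$, then $d\ge2k+1$, and $K$ embeds by general position. We assume $d\ge6$ from now on.

We first assemble the complement into a homotopy sphere, cut into pieces dual to the simplices of $K$. We then replace these pieces by balls, one at a time.

### 4.1 A homotopy sphere

Take the complement $E$ in the form given by Lemma 2.7. Attach a $d$-cell to $E_\emptyset$ along a sphere representing $1$, and keep the same notation. This adds to $\Omega_\emptyset$ a generator of degree $d=q(\emptyset)-1$, whose boundary is the sum of the generators of the vertices. So the description of $\Omega_\sigma$ in Observation 2.5 now holds with $\tau=\emptyset$ allowed.

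By descending induction on $\sigma\in\mathcal P^\triangleleft$, define finite complexes
$$\mathsf N_\sigma=\bigcup_{\tau\supsetneq\sigma}\mathsf B_\tau,\qquad \mathsf S_\sigma=\mathsf N_\sigma\cup_{\partial E_\sigma}E_\sigma,\qquad \mathsf B_\sigma=\operatorname{cone}(\mathsf S_\sigma).$$
The first union is the strict colimit, which is also a homotopy colimit.

**Lemma 4.2.** *There is a homotopy equivalence $\mathsf S_\sigma\simeq S^{q(\sigma)-1}$. If $\tau\supset\sigma$ has one more vertex than $\sigma$, the collapse map $\mathsf S_\sigma\to\mathsf B_\tau/\mathsf S_\tau$ has degree $\pm1$.*

*Proof.* The spaces $\mathsf B_\sigma$ are contractible, so $C_*(\mathsf B_\sigma,E_\sigma)\simeq\Omega_\sigma[1]$ naturally. Taking colimits, and using excision,
$$C_*(\mathsf S_\sigma,E_\sigma)\simeq C_*(\mathsf N_\sigma,\partial E_\sigma)\simeq\Omega_{>\sigma}[1].$$
Here $\Omega_{>\sigma}\subset\Omega_\sigma$ is spanned by the simplices $\tau\supsetneq\sigma$. Therefore
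$$C_*(\mathsf B_\sigma,\mathsf S_\sigma)\simeq(\Omega_\sigma/\Omega_{>\sigma})[1]=\mathbb Z[q(\sigma)],$$
and $\mathsf S_\sigma$ is a homology sphere. Under these identifications, the degree of the collapse map is the coefficient of $\tau$ in the differential of $\sigma$. This coefficient is $\pm1$.

The map $\partial E_\sigma\to\mathsf N_\sigma$ is a homotopy colimit of the $2$-connected maps $E_\tau\to\mathsf B_\tau$, so it is $2$-connected. Hence so is $E_\sigma\to\mathsf S_\sigma$, and $\mathsf S_\sigma$ is simply connected. ∎

### 4.2 Dissections

Let $I$ be the set of vertices of $K$ together with an extra element $\infty$. Cover $\mathsf S_\emptyset$ by the subcomplexes $Y_v=\mathsf B_v$ and $Y_\infty=E_\emptyset$. For non-empty $J\subset I$, put $Y_J=\bigcap_{i\in J}Y_i$. The non-empty intersections are $Y_\sigma=\mathsf B_\sigma$ and $Y_{\sigma\cup\infty}=E_\sigma$.

**Definition 4.3.** A *dissection* consists of a closed stably framed $d$-manifold $M$, a map $g\colon M\to\mathsf S_\emptyset$, and a covering by compact sets $M_i$ with $g(M_i)\subset Y_i$. We require the following.

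1. The map $g$ is framed bordant to a homotopy equivalence from $S^d$.
2. Each $M_J=\bigcap_{i\in J}M_i$ is a manifold of codimension $|J|-1$, with boundary $\bigcup_{J'\supsetneq J}M_{J'}$.
3. The interior of $M_J$ has a neighbourhood $\operatorname{int}(M_J)\times\Delta^J$, on which the covering is pulled back from the covering of $\Delta^J$ by the dual cells of its vertices.

Write $B_\sigma=M_\sigma$, $W_\sigma=M_{\sigma\cup\infty}$ and $N_\sigma=\bigcup_{\tau\supsetneq\sigma}B_\tau$. Then $\dim B_\sigma=q(\sigma)$ and $\partial B_\sigma=N_\sigma\cup W_\sigma$. We set $\partial B_\emptyset=M$. All pieces inherit compatible stable framings, so the restrictions of $g$ are normal maps with respect to the trivial bundle.

**Lemma 4.4.** *There is a piecewise linear dissection. In any dissection, each map $\partial B_\sigma\to\mathsf S_\sigma$ has degree $\pm1$.*

*Proof.* The subspace $\bigcup_JY_J\times\Delta^J$ of $\mathsf S_\emptyset\times\Delta^I$ projects by a homotopy equivalence to $\mathsf S_\emptyset$. Choose a homotopy equivalence from $S^d$ to it, with components $g$ and $\kappa$. If the $i$-th coordinate of $\kappa(z)$ is positive, then $g(z)\in Y_i$. This remains true after replacing $\kappa$ by a simplicial approximation.

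Let $M_i$ be the preimage under $\kappa$ of the dual cell of the vertex $i$. Conditions (2) and (3) are the transversality of a simplicial map to dual cells [Coh67].

The statement on degrees holds for $\sigma=\emptyset$ by condition (1). Let $\tau\supset\sigma$ have one more vertex. The collapse $\partial B_\sigma\to B_\tau/\partial B_\tau$ preserves fundamental classes, and $g$ carries it to the collapse of Lemma 4.2. So the statement passes from $\sigma$ to $\tau$. ∎

**Observation 4.5.** Let $T\to Y_J$ be a framed bordism, relative to the boundary, from $M_J$ to $M'_J$. We regard it as trivial over a collar of the boundary. Away from that collar, deform $g$ to be constant in the $\Delta^J$-direction, and attach $T\times\Delta^J$ to $M\times[0,1]$.

The new boundary is a dissection in which $M_J$ has been replaced by $M'_J$. Each $M_{J'}$ with $J'\subsetneq J$ acquires a copy of $T\times\Delta^{J\setminus J'}$, and the other pieces are unchanged.

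Applying this first to $W_\sigma$ and then to $B_\sigma$, we can realize any framed bordism of $(B_\sigma,W_\sigma)$ relative to $N_\sigma$. Only pieces indexed by faces of $\sigma$, including $\emptyset$, are affected.

**Proposition 4.6.** *There is a dissection in which every $W_\sigma\to E_\sigma$ is a homotopy equivalence, every $B_\sigma$ with $\sigma\neq\emptyset$ is a ball, and $M\cong S^d$.*

*Proof.* We treat the simplices in order of increasing $q=q(\sigma)\ge3$. By Observation 4.5, no step disturbs an earlier one.

Suppose that all $\tau\supsetneq\sigma$ have been treated. By gluing, $(N_\sigma,\partial N_\sigma)\to(\mathsf N_\sigma,\partial E_\sigma)$ is a homotopy equivalence of pairs. By Lemma 4.4, it carries the fundamental class to the image of a fundamental class of the homotopy sphere $\mathsf S_\sigma$.

Cap product with that class therefore gives duality for $\mathsf S_\sigma$ and for $(\mathsf N_\sigma,\partial E_\sigma)$. The five lemma gives $H^*(E_\sigma)\cong H_{q-1-*}(E_\sigma,\partial E_\sigma)$. Since $E_\sigma$ is simply connected, $(E_\sigma,\partial E_\sigma)$ is a Poincaré pair. For $\sigma\ne\emptyset$ we thus have a degree one normal map to a Poincaré triad,
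$$(B_\sigma;N_\sigma,W_\sigma)\to(\mathsf B_\sigma;\mathsf N_\sigma,E_\sigma). \tag{4.1}$$
We show that it is framed bordant, relative to $N_\sigma$, to a homotopy equivalence of triads.

*The cases $q=3,4$.* All manifolds are still piecewise linear. If $N_\sigma$ is empty, which always holds for $q=3$, the target of (4.1) is equivalent to $(D^q,S^{q-1})$.

Otherwise $q=4$, and $N_\sigma$ is a disjoint union of oriented $3$-balls. Embed it in $S^3$ preserving orientations, and let $W$ be the closure of the complement. The boundary spheres have zero sum in $H_2(E_\sigma)=\pi_2(E_\sigma)$, because together they bound $W_\sigma$. Hence $\partial N_\sigma\to E_\sigma$ extends over $W$.

The resulting map $S^3\to\mathsf S_\sigma$ has degree $\pm1$, as one sees by collapsing $E_\sigma$. It also induces an isomorphism $H_*(S^3,W)\to H_*(\mathsf S_\sigma,E_\sigma)$. So $W\to E_\sigma$ is a homology equivalence of simply connected spaces.

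In both situations, the target of (4.1) is equivalent under $N_\sigma$ to a manifold triad $(D^q;N_\sigma,W)$. The set $[(D^q,N_\sigma),(G/PL,*)]$ has one element, because $G/PL$ is simply connected. By (A.4c), the map (4.1) is normally bordant relative to $N_\sigma$ to the identity of this triad. The bundle over $D^q\times[0,1]$ has a trivialization extending the given one on $D^q\times0\cup N_\sigma\times[0,1]$. So the bordism is framed.

*The case $q=5$.* From here on we work with topological manifolds. The surgery obstruction of $W_\sigma\to E_\sigma$, relative to the boundary, equals that of $\partial B_\sigma\to\mathsf S_\sigma$. It vanishes because the latter normal map bounds. By (A.4a) in dimension four, we may make $W_\sigma\to E_\sigma$ a homotopy equivalence. Since $L_5(\mathbb Z)=0$, we may then make $B_\sigma$ contractible, relative to its boundary.

*The case $q\ge6$.* Both $E_\sigma$ and $\mathsf B_\sigma$ are simply connected, so the $\pi$–$\pi$ theorem (A.4b) applies.

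In each case $B_\sigma$ is now contractible, and its boundary is a homotopy sphere. It is a ball by (A.4d).

*The last step $\sigma=\emptyset$.* The surgery obstruction of $W_\emptyset\to E_\emptyset$ equals that of $g$. It vanishes by condition (1) of Definition 4.3. By (A.4a), we may make $W_\emptyset\to E_\emptyset$ a homotopy equivalence. Then $g$ is a homotopy equivalence, so $M\cong S^d$. ∎

*Proof of Theorem 4.1.* The complex $K$ is the union of its dual cones $D(\sigma)$, and $D(\sigma)$ is the cone on $\bigcup_{\tau\supsetneq\sigma}D(\tau)$. We embed $D(\sigma)$ in $B_\sigma$ by descending induction on $\sigma$. The base of the cone is already embedded in $N_\sigma\subset\partial B_\sigma$. Since $B_\sigma$ is a ball, we extend by coning to its centre.

The interiors of the balls $B_\sigma$ are pairwise disjoint. So we obtain an embedding $K\to M\cong S^d$. It misses the interior of $W_\emptyset$, which is non-empty, and hence gives an embedding in $\mathbb R^d$. ∎

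This completes the proof of Theorem 2.6, and with it that of Theorem A.

## 5. Exit paths

Let $X$ be a compact stratified space triangulated by $K$. Let $\mathcal W$ be the set of relations $\sigma\subset\tau$ in $\mathcal P$ whose two open simplices lie in the same stratum of $X$. The triangulation gives a functor $\lambda\colon\mathcal P\simeq\mathsf{Exit}(K)\to\mathsf{Exit}(X)$.

**Lemma 5.1.** *The functor $\lambda$ is a localization at $\mathcal W$, and $\omega_{\mathcal P}$ sends $\mathcal W$ to equivalences.*

*Proof.* By (A.6), restriction along $\lambda$ is the inclusion of the sheaves constructible for $X$ into those constructible for $K$. Its image consists of the functors on $\mathcal P$ that invert $\mathcal W$. So $\mathcal P[\mathcal W^{-1}]\to\mathsf{Exit}(X)$ induces an equivalence on functor categories, and is therefore fully faithful. It is essentially surjective because every point is joined within its stratum to a barycentre. (For conically smooth refinements, compare [AFT17].)

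The dual of $C^*_c(U_\sigma)$ computes the local homology of $X$ along the open simplex $\sigma$. Local homology is locally constant along the strata, because $X$ is locally of the form $\mathbb R^i\times\mathsf C(Z)$. This gives the second claim. ∎

**Lemma 5.2.** *The natural map $\omega_{\mathcal P}\to\lambda^*\omega_{\mathsf{Exit}(X)}$ is an equivalence on $\mathcal P^\triangleleft$, preserving the unit class.*

*Proof.* Limits of diagrams on $\mathsf{Exit}(X)$ can be computed after restriction along the localization $\lambda$. This settles the object $\emptyset$ and the unit class.

For $\sigma\in\mathcal P$, put $h_\sigma=C_*\mathrm{Map}_{\mathcal P}(\sigma,-)$, so that $\omega_{\mathcal P}(\sigma)=\lim h_\sigma$. Left Kan extension gives $\lambda_!h_\sigma=C_*\mathrm{Map}(\lambda\sigma,-)$. So the map in question is obtained by applying $\lim_{\mathcal P}$ to the unit $h_\sigma\to\lambda^*\lambda_!h_\sigma$.

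The functor $\lambda^*\lambda_!$ is the localization of $\mathrm{Fun}(\mathcal P,D(\mathbb Z))$ at the maps $h_\tau\to h_{\tau'}$, for $\tau'\subset\tau$ in $\mathcal W$, and their shifts. The functor $\lim_{\mathcal P}$ inverts these maps by Lemma 5.1. It preserves colimits because $\mathcal P$ is finite. It therefore inverts the unit as well. ∎

*Proof of Theorem B.* By Lemma 5.2, a $d$-complement of $\mathsf{Exit}(X)$ restricts to a $d$-complement of $\mathcal P$.

Conversely, a $d$-complement of $\mathcal P$ sends $\mathcal W$ to homology equivalences of simply connected spaces, by Lemma 5.1. Hence it descends to $\mathsf{Exit}(X)^\triangleleft$. So does the equivalence identifying its chains, by Lemma 5.2. The theorem now follows from Theorem 2.6. ∎

*Proof of Corollary C.* Definition 2.4 refers only to the $(\infty,1)$-category $\mathcal C$. A stratified homotopy equivalence induces an equivalence of exit-path categories. ∎

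## 6. Future outlook

Three questions are not settled here.

*The least order.* The estimates of embedding calculus suggest that $(r+1)(d-k-2)\ge d-3$ should suffice in Theorem A. For $r=2$ this is Weber's range. Our argument needs more points, because Construction 3.3 spends one of them on the ball surrounding $U_\sigma$.

*Spaces of embeddings.* We have treated existence only. It is natural to expect that formal embeddings also determine isotopy classes.

*Conical smoothness.* Our embeddings are piecewise linear. A conically smooth embedding is subject to further tangential conditions, as is already the case for smooth manifolds. In particular, our results do not decide Andrade's conjecture, which concerns that finer notion.

## Appendix A. Auxiliary background

**(A.1) Seifert–van Kampen** [HA, Theorem A.3.1]. Let $i\mapsto O_i$ be a functor from a small category to the open subsets of a space $Z$. Suppose that for each $z\in Z$, the full subcategory of those $i$ with $z\in O_i$ is weakly contractible. Then $\operatorname{colim}O_i\to Z$ is a weak equivalence.

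**(A.2) Hilton's theorem** [Hil55]. For $n\ge2$, the group $\pi_j$ of a finite wedge of $n$-spheres is a direct sum indexed by the basic Whitehead products of the inclusions. A product of weight $w$ contributes $\pi_j(S^{w(n-1)+1})$.

**(A.3) Convergence theorems.**

- (Eilenberg–Moore; see [Dwy74].) If $Z\to B$ is a map with $B$ simply connected and with fibre $F$, then $C_*F\simeq\operatorname{Tot}C_*(Z\times B^\bullet)$.
- (Bousfield [Bou87, Theorem 3.2].) Let $Z^\bullet$ be a cosimplicial space with simply connected terms. Suppose that $N^s\widetilde H_t(Z^\bullet;\mathbb Z)=0$ for $t\le s$, and that for each $n$ only finitely many of the groups $N^s\widetilde H_{s+n}(Z^\bullet;\mathbb Z)$ are non-zero. Then $C_*\operatorname{Tot}Z^\bullet\to\operatorname{Tot}C_*Z^\bullet$ is an equivalence, with any constant coefficients.

**(A.4) Surgery.** The topological versions of (a) and (b) rest on [KS77, FQ90].

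- **(a)** Consider a degree one normal map from a compact topological $n$-manifold, $n\ge4$, to a simply connected Poincaré pair, restricting to a homotopy equivalence of boundaries. It is normally bordant relative to the boundary to a homotopy equivalence if and only if an obstruction in $L_n(\mathbb Z)$ vanishes. This group is zero for odd $n$. The obstruction is a normal bordism invariant, and it is unchanged by gluing on a homotopy equivalence along the boundary. See [Wal99, §3], and [FQ90, Theorem 11.3A] for $n=4$.
- **(b)** Let $(B;N,W)\to(Y;Y_0,Y_1)$ be a degree one normal map to a Poincaré triad of dimension at least six, restricting to a homotopy equivalence of pairs on $(N,\partial N)$. If $Y$ and $Y_1$ are simply connected, it is normally bordant relative to $N$ to a homotopy equivalence of triads [Wal99, Theorem 3.3].
- **(c)** Let $Y$ be a compact piecewise linear manifold, and $Y_0\subset\partial Y$ a submanifold of codimension zero. Degree one piecewise linear normal maps to $(Y,\partial Y)$ that are the identity on $Y_0$ are classified, up to normal bordism relative to $Y_0$, by $[(Y,Y_0),(G/PL,*)]$. The space $G/PL$ is simply connected [Wal99, §10; MM79].
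- **(d)** A closed topological manifold homotopy equivalent to a sphere is a sphere. By the generalized Schoenflies theorem, a compact contractible manifold whose boundary is a homotopy sphere is then a ball.

**(A.5) Approximation** [Bry72]. A topological embedding of a polyhedron in a piecewise linear manifold without boundary, in codimension at least three, can be approximated by piecewise linear embeddings.

**(A.6) Exit paths** [HA, §A.9]. Let $X$ be paracompact, locally of singular shape, and conically stratified over a poset with the ascending chain condition. Then constructible sheaves of spaces on $X$ are equivalent to functors on $\mathsf{Exit}(X)$, compatibly with pullback. For a finite complex stratified by its open simplices, $\mathsf{Exit}(K)\simeq\mathcal P$ [HA, §A.6].
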